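\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,enumerate,amsmath,amssymb,amsthm,hyperref}

\newcommand{\abs}[1]{\left\lvert{#1}\right\rvert}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator*{\essinf}{ess\,inf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Liv\v{s}ic theorem: the sharp modulus]{Liv\v{s}ic theorem for
diffeomorphism cocycles: the sharp modulus of continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how regular the fiber maps of a H\"older diffeomorphism cocycle must be for the Liv\v{s}ic theorem to hold. If their derivatives have a modulus of continuity $\omega$ with
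$\int_0 \frac{\log(1/\omega(r))}{r\log^2 r}\,dr=\infty$, then trivial periodic data make the cocycle a coboundary in the group of homeomorphisms, and in the group of diffeomorphisms under a mild decay condition on $\omega$. This extends the $C^{1+\beta}$ theorem of Avila, Kocsard and Liu. If the integral converges, we construct counterexamples on every closed manifold of dimension at least two. In particular, the Liv\v{s}ic theorem is false for $C^1$-diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a homeomorphism of a compact metric space $M$ and let $G$ be a topological group. A continuous map $A\colon M\to G$, regarded as a cocycle over $f$, is a \emph{coboundary} in $G$ if the cohomological equation
\begin{equation}\label{eq:coh}
A(x)=u(f(x))\,u(x)^{-1},\quad\forall x\in M,
\end{equation}
has a continuous solution $u\colon M\to G$, called a \emph{transfer map}. A coboundary satisfies the \emph{periodic orbit condition} (POC):
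\[
A(f^{n-1}(p))\cdots A(p)=e_G,\quad\forall p\in\Fix(f^n),\ \forall n\geq1.
\]
Liv\v{s}ic \cite{Liv71,Liv72} proved the converse when $f$ is hyperbolic, $A$ is H\"older and $G$ has a complete bi-invariant distance.

For other groups, the first results required the cocycle to be close to the identity; see \cite{NT,LW} for groups of diffeomorphisms. Kalinin \cite{Kal} removed this restriction for matrix groups by comparing Lyapunov exponents with periodic data, and Grabarnik and Guysinsky \cite{GG} did so for Banach rings.

For groups of diffeomorphisms, Kocsard and Potrie \cite{KP} reduced the problem to the vanishing of the fibered Lyapunov exponents. They proved this vanishing for $C^1$-diffeomorphisms of the circle, and conjectured that their result extends to all dimensions. Avila, Kocsard and Liu \cite{AKL}, who also report independent work of Guysinsky, proved it in all dimensions for $C^{1+\beta}$-diffeomorphisms, using Pesin theory. To our knowledge this is the best result so far for trivial periodic data. Later work, such as \cite{Sad18,Sad26}, treats bounded or conjugate periodic data, again with H\"older derivatives.

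The range between $C^1$ and $C^{1+\beta}$ remained open. Pesin theory is known to fail in class $C^1$ \cite{Pugh,BCS}. Periodic approximation of exponents can fail for continuous linear cocycles \cite{Boc25} and for diffeomorphism cocycles \cite{Hur}. None of these examples, however, is a H\"older cocycle satisfying POC. For real cocycles, the sharp regularity in the \emph{base} variable is the Dini condition \cite{JZ}. Here we keep the dependence on the base H\"older and find the sharp regularity in the \emph{fiber} variable.

\subsection{Main results}

Throughout, $f\colon M\to M$ is a hyperbolic homeomorphism and $N$ is a closed connected smooth manifold of dimension $q\geq1$. A \emph{modulus} is a continuous, concave, nondecreasing function $\omega\colon[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. We write $\Diff^{1,\omega}(N)$ for the group of $C^1$-diffeomorphisms whose derivative has a multiple of $\omega$ as a modulus of continuity. Precise definitions are in \S\ref{sec:prelim}. We call $\omega$ \emph{admissible} if
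\begin{equation}\label{eq:adm}
\int_0^{1/e}\frac{\log(1/\omega(r))}{r\log^2r}\,dr=\infty,
\end{equation}
and we put $\tilde\omega(r):=\int_0^r\omega(s)s^{-1}ds$. When $\tilde\omega$ is finite, it is a modulus and $\tilde\omega\geq\omega$.

\begin{theorem}\label{thm:pos}
Let $\omega$ be admissible and let $A\colon M\to\Diff^{1,\omega}(N)$ be a H\"older cocycle satisfying POC.
\begin{enumerate}[(i)]
\item Equation \eqref{eq:coh} has a solution $u\colon M\to\Homeo(N)$ that is H\"older for the uniform distance. The maps $u(x)^{\pm1}$ are H\"older with every exponent less than $1$, uniformly in $x$.
\item If $\tilde\omega$ is finite and admissible, then $u$ is a continuous map into $\Diff^1(N)$. Moreover, there are $C,\gamma>0$ such that
\begin{align*}
\norm{Du(x)(y)-Du(x')(y)}&\leq C\,\tilde\omega\big(d(x,x')^\gamma\big),\\
\norm{Du(x)(y)-Du(x)(y')}&\leq C\big(\omega(r)\log(1/r)+\tilde\omega(r)\big),
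\end{align*}
for all $x,x'\in M$ and $y,y'\in N$ with $\abs{y-y'}\leq r\leq1/e$.
\end{enumerate}
\end{theorem}

The proof only needs $A$ to be bounded in $\Diff^{1,\omega}(N)$ and H\"older for the uniform distance. Condition \eqref{eq:adm} cannot be weakened:

\begin{theorem}\label{thm:neg}
Suppose that $\omega$ is not admissible, $M$ is infinite and $\dim N\geq2$. Then there is a Lipschitz cocycle $A\colon M\to\Diff^{1,\omega}(N)$ which satisfies POC and is not a coboundary in $\Homeo(N)$. It can be chosen to preserve any given smooth volume.
\end{theorem}

\begin{corollary}\label{cor:sharp}
Let $M$ be infinite and $\dim N\geq2$. The modulus $\omega$ is admissible if and only if every H\"older cocycle $M\to\Diff^{1,\omega}(N)$ satisfying POC is a coboundary in $\Homeo(N)$. If $\omega(r)=O(\abs{\log r}^{-p})$ for some $p>1$, the same holds with $\Diff^1(N)$ in place of $\Homeo(N)$.
\end{corollary}

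For example, none of the moduli given near $0$ by
\[
\omega(r)=\exp\left(-\frac{\abs{\log r}}{(\log\abs{\log r})^{a}}\right),\qquad a>0,
\]
is H\"older, and the Liv\v{s}ic theorem with $C^1$ transfer maps holds for them exactly when $a\leq1$. A modulus is also admissible as soon as $\omega(r)\leq r^\beta$ along \emph{some} sequence $r\to0$, for some $\beta>0$; this does not even imply that $\tilde\omega$ is finite. On the other hand, Theorem~\ref{thm:neg} disproves the $C^1$ form of the conjecture of \cite{KP} in every dimension greater than one, over every infinite base.

For $\omega(r)=r^\beta$, Theorem~\ref{thm:pos} and interpolation give a transfer map that is H\"older into $\Diff^{1+\beta'}(N)$ for every $\beta'<\beta$. Some loss of regularity along the fibers is unavoidable, even on the circle:

\begin{proposition}\label{prop:loss}
Let $M$ be infinite.
\begin{enumerate}[(i)]
\item If $\tilde\omega$ is infinite, some Lipschitz cocycle $M\to\Diff^{1,\omega}(N)$ satisfies POC and is not a coboundary in $\Diff^1(N)$.
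\item If $0<\beta<1$, some Lipschitz cocycle $M\to\Diff^{1+\beta}(N)$ satisfies POC and is not a coboundary in $\Diff^{1+\beta}(N)$.
\end{enumerate}
\end{proposition}

In \cite[Theorems A and 3.1]{KP} and \cite[Theorem 1.1]{AKL} the transfer map is stated to be exactly as regular as the cocycle. By Proposition~\ref{prop:loss}, that part of those statements has to be relaxed; the vanishing of the exponents proved there is not affected. For this reason we construct the transfer map directly.

The proof of Theorem~\ref{thm:pos} follows the strategy of \cite{Kal,KP,AKL}: an orbit with a positive exponent is shadowed by an orbit lying over a periodic point, which contradicts POC. The new ingredient is a quantitative form of the temperedness of Pesin's constants (Lemma~\ref{lem:temp}), and this is where \eqref{eq:adm} comes from. The proof of Theorem~\ref{thm:neg} inserts small perturbations at moments of large distortion, an idea familiar from the work of Ma\~n\'e and Bochi \cite{Boc02}. We arrange the insertions in nested words, so that POC holds by formal cancellation.

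\section{Preliminaries and notations}\label{sec:prelim}

The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{$C^{1,\omega}$-distance on groups of diffeomorphisms}

Embed $N$ in a Euclidean space and give it the induced Riemannian metric. For a $C^1$ map $g$ from $N$ to that space, we regard $Dg(y)$ as a square matrix vanishing on the normal space at $y$. With $\norm{\cdot}_0$ the supremum norm, put
\[
\norm{g}_{1,\omega}:=\norm{g}_0+\norm{Dg}_0+\sup_{y\neq y'}\frac{\norm{Dg(y)-Dg(y')}}{\omega(\abs{y-y'})}.
\]
We give $\Diff^{1,\omega}(N)$ the distance $\norm{g-h}_{1,\omega}+\norm{g^{-1}-h^{-1}}_{1,\omega}$. Right composition with a $C^{1,\omega}$-diffeomorphism is a bounded operator for this norm. So our examples are also Lipschitz when, as in \cite{AKL}, one measures the distance from $g\circ h^{-1}$ and $h\circ g^{-1}$ to the identity.

By concavity, $\omega(Kr)\leq K\omega(r)$ for $K\geq1$, and $r\leq C\omega(r)$ on bounded intervals. The substitution $r=e^{-t}$ shows that \eqref{eq:adm} is equivalent to
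\begin{equation}\label{eq:admsum}
\sum_{m\geq1}\frac{1}{m^2}\log\frac{1}{\omega(e^{-cm})}=\infty
\end{equation}
for one, and then every, $c>0$.

\subsection{Hyperbolic homeomorphisms}

We use the term as in \cite[Definition 2.1]{AKL}: $f$ is bi-Lipschitz and transitive, it has local product structure, and $f$ and $f^{-1}$ contract local stable and unstable sets, respectively, at a uniform exponential rate. Transitive Anosov diffeomorphisms, basic sets and transitive subshifts of finite type are examples. Fix a Lipschitz constant $\Theta\geq2$ for $f^{\pm1}$. We only need the following standard facts (see \cite[Chapter 7]{Rue}, \cite[\S\S6.4, 18.1]{KH}).
\begin{enumerate}[(H1)]
\item Some forward orbit is dense.
\item For every small $\varepsilon>0$ there is $\delta>0$ such that every $\delta$-pseudo-orbit is $\varepsilon$-shadowed by an orbit. If the pseudo-orbit has period $n$, so does the orbit.
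\item There are $\varepsilon_0,\tau>0$ such that, if $d(f^ix,f^ix')\leq\varepsilon_0$ for $0\leq i\leq n$, then $d(f^ix,f^ix')\leq Ce^{-\tau\min(i,n-i)}$ for these $i$.
\end{enumerate}
They give the following form of the Anosov closing lemma.

\begin{lemma}\label{lem:close}
There are $\ell\in\mathbb N$ and $c_1>0$ with the following property. Given $x\in M$, $n\geq1$ and $m\geq0$, there exist $k\in[0,2m+\ell]$ and $p\in\Fix(f^{n+k})$ such that
\[
d(f^ix,f^ip)\leq Ce^{-\tau(m+\min(i,n-i))},\quad 0\leq i\leq n.
\]
If $d(x,f^nx)\leq c_1\Theta^{-m}$, one can take $k=0$.
\end{lemma}

\begin{proof}
Take $\delta$ from (H2) for a small $\varepsilon\leq\varepsilon_0/2$. By (H1) and compactness, any point can be joined to any other by a $\delta$-pseudo-orbit with at most $\ell$ steps. Close the orbit segment from $f^{-m}x$ to $f^{n+m}x$ in this way, and apply (H2) and (H3).

For the last assertion, shadow instead the periodic repetition of $x,\dots,f^{n-1}x$. At each time $i\in[-m,n+m]$ this pseudo-orbit is within $\sum_{j\geq0}\Theta^{m-j}d(x,f^nx)\leq2c_1$ of $f^ix$. So (H3) applies again if $c_1$ is small.
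\end{proof}

\subsection{Cocycles and coboundaries}

Write $A^n(x):=A(f^{n-1}x)\circ\cdots\circ A(x)$ and $A^{-n}(x):=A^n(f^{-n}x)^{-1}$ for $n\geq1$, and $A^0(x):=\id$. In \S\S\ref{sec:shadow}--\ref{sec:transfer} we assume that $A$ satisfies POC and that, for some $\alpha>0$,
\begin{equation}\label{eq:hyp}
\sup_{x}\norm{A(x)^{\pm1}}_{1,\omega}<\infty,\qquad \norm{A(x)-A(x')}_0\leq Cd(x,x')^\alpha.
\end{equation}
These assumptions also hold for the cocycle $x\mapsto A^{-1}(x)$ over $f^{-1}$. So estimates for positive iterates carry over to negative ones.

Let $g=A(x)-A(x')$. Integrating $Dg$ along geodesics of length $r$ gives $r\norm{Dg}_0\leq2\norm{g}_0+Cr\omega(r)$. With $r=d(x,x')^{\alpha/2}$ we obtain
\begin{equation}\label{eq:interp}
\norm{DA(x)-DA(x')}_0\leq C\omega\big(d(x,x')^{\alpha/2}\big).
\end{equation}
Note also that, by POC,
\begin{equation}\label{eq:wrap}
A^j(p)=A^{j-n}(p),\quad\forall p\in\Fix(f^n),\ \forall j\in\Z.
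\end{equation}

\subsection{Fibered Lyapunov exponents}

Consider the skew-product $F(x,y):=(f(x),A(x)y)$ on $M\times N$. For $z=(x,y)$ let $\partial F^n_z$ be the derivative of $A^n(x)$ at $y$. By \eqref{eq:interp} this is a continuous linear cocycle over $F$. Its Lyapunov exponents with respect to ergodic $F$-invariant measures are the \emph{fibered exponents}. We use Oseledets' theorem, and the fact \cite{Sch} that
\[
\lim_{n\to+\infty}\frac1n\log\max_z\norm{\partial F^n_z}
\]
is the supremum of the top fibered exponents of all ergodic measures. Put
\[
\Gamma(n):=\max\{\norm{DA^j(x)}_0 : x\in M,\ \abs{j}\leq n\}.
\]

\subsection{Lyapunov exponents and coboundaries}

Theorem~\ref{thm:pos} is the combination of the next two statements, in which POC and \eqref{eq:hyp} are assumed.

\begin{theorem}\label{thm:exp}
If $\omega$ is admissible, then $\log\Gamma(n)=o(n)$.
\end{theorem}

\begin{proposition}\label{prop:transfer}
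If $\log\Gamma(n)=o(n)$, then assertions (i) and (ii) of Theorem~\ref{thm:pos} hold.
\end{proposition}

\section{Some summability lemmas}

The first lemma will be applied to the logarithm of a Pesin constant.

\begin{lemma}\label{lem:temp}
Let $F$ preserve a probability measure $\mu$, and let $g\geq0$ be a finite measurable function such that $g\circ F-g$ is bounded. Put
$b_n:=\essinf\max_{0\leq i\leq n}g\circ F^i$.
Then $\sum_{n\geq1}b_n/n^2<\infty$.
\end{lemma}

\begin{proof}
Choose $s_0$ with $\mu\{g\leq s_0\}\geq1/2$, and let $\nu(s):=\mu\{g\leq s<g\circ F\}$. By Fubini's theorem,
\[
\int_0^\infty\nu(s)\,ds=\int(g\circ F-g)^+\,d\mu<\infty.
\]
If $s_0\leq s<b_n$, then almost every point of $\{g\leq s\}$ visits $\{g\leq s<g\circ F\}$ at one of the times $0,\dots,n-1$. Hence $n\nu(s)\geq1/2$. Since $\sum_{n\geq t}n^{-2}\leq2/t$ for all $t>0$,
\[
\sum_{n\geq1}\frac{(b_n-s_0)^+}{n^2}=\int_{s_0}^\infty\sum_{n:\,b_n>s}\frac1{n^2}\,ds\leq4\int_{s_0}^\infty\nu(s)\,ds<\infty.\qedhere
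\]
\end{proof}

The second lemma turns subexponential growth into boundedness.

\begin{lemma}\label{lem:bounded}
Let $(\Gamma(n))_{n\geq0}$ be nondecreasing, with $\Gamma(0)=1$ and $\log\Gamma(n)=o(n)$. Let $\Omega_m>0$ decrease to $0$, with $\sum_{m\geq1}m^{-2}\log(1/\Omega_m)=\infty$. If
\begin{equation}\label{eq:rec}
\Gamma(n)\leq\Gamma(2m+\ell)+\Omega_m\max_{i+j=n-1}\Gamma(i)\Gamma(j),\quad\forall n\geq1,\ \forall m\geq0,
\end{equation}
then $\Gamma$ is bounded.
\end{lemma}

\begin{proof}
It suffices to find one $m$ with $4\Omega_m\Gamma(2m+\ell)\leq1$, because then \eqref{eq:rec} gives $\Gamma(n)\leq2\Gamma(2m+\ell)$ by induction on $n$.

Suppose $\Gamma$ is unbounded, and let $a$ be the least concave majorant of the sequence $\log\Gamma$. Then $a(n)=o(n)$, and the slopes $\lambda_n:=a(n)-a(n-1)$ are positive, nonincreasing and tend to $0$. Put $D_n:=a(n)-n\lambda_n\geq0$, so that $\Gamma(i)\leq e^{D_n+\lambda_ni}$ for all $i$. The identity
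\[
\frac{D_n}{n(n-1)}=\frac{a(n-1)}{n-1}-\frac{a(n)}{n}
\]
shows that $\sum D_n/n^2<\infty$. Hence there are arbitrarily large $n$ such that
\[
e^{D_n}\leq\Omega_m^{-1/2},\qquad m:=\lfloor n/5\rfloor.
\]
Replacing $n$ by the last index with the same slope leaves $D_n$ unchanged and preserves this inequality. So we may assume $\lambda_{n+1}<\lambda_n$, and then $a(n)=\log\Gamma(n)$ by the minimality of $a$.

For large $n$ we have $2m+\ell\leq n/2$. Dividing \eqref{eq:rec} by $\Gamma(n)=e^{D_n+\lambda_nn}$ gives $1\leq e^{-\lambda_nn/2}+\Omega_m^{1/2}$, and so $e^{\lambda_nn/2}\leq2$. Therefore $\Gamma(2m+\ell)\leq2\Omega_m^{-1/2}$, and $4\Omega_m\Gamma(2m+\ell)\leq8\Omega_m^{1/2}\leq1$. So $\Gamma$ is bounded after all.
\end{proof}

\section{Fiber-wise shadowing and vanishing of the exponents}\label{sec:shadow}

Let $\mu$ be an ergodic $F$-invariant measure with top fibered exponent $\lambda>0$, and let $\kappa>0$ be a number that is not one of its exponents. At an Oseledets regular point $z=(x,y)$, split $T_yN$ into the sum of the Oseledets spaces with exponents greater than $\kappa$ and the sum of the others. Let $\Pi^+_z$ and $\Pi^-_z$ be the corresponding projections, and define
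\[
K_\kappa(z):=\sum_{j\geq0}e^{-\kappa j}\norm{\partial F^j_z\,\Pi^-_z}+\sum_{j\geq0}e^{\kappa j}\norm{\partial F^{-j}_z\,\Pi^+_z}.
\]
This is finite and at least $1$. For all $j\in\Z$ we have
\[
\partial F^j_{F(z)}\Pi^\pm_{F(z)}=\partial F_{F^j(z)}\big(\partial F^j_z\,\Pi^\pm_z\big)(\partial F_z)^{-1},
\]
and therefore
\begin{equation}\label{eq:incr}
\abs{\log K_\kappa(F(z))-\log K_\kappa(z)}\leq2\log\Gamma(1).
\end{equation}

Write $z_i=(x_i,y_i):=F^i(z)$ and $B_i:=\partial F_{z_i}$. The next lemma is a finite-time version of the Lyapunov--Perron method.

\begin{lemma}\label{lem:perron}
Let $n\geq1$ and $K\geq\max_{0\leq i\leq n}K_\kappa(z_i)$.
\begin{enumerate}[(a)]
\item For $0\leq i<n$, let $g_i$ be a $C^1$ map from the closed $r$-ball of $T_{y_i}N$ to $T_{y_{i+1}}N$. Suppose that
\[
\norm{Dg_i-B_i}_0\leq\frac1{2K},\qquad\sum_{i<n}e^{\kappa(n-i-1)}\abs{g_i(0)}\leq\frac r{2K}.
\]
Then there are $v_0,\dots,v_n$ with $\abs{v_i}\leq r$ and $v_{i+1}=g_i(v_i)$.
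\item If $\kappa<\lambda$ and $B_i'$ are linear maps with $\norm{B_i'-B_i}\leq1/(2K)$, then
\[
\norm{B'_{n-1}\cdots B'_0}\geq e^{\kappa n}/(2K^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Give $\prod_{i=0}^nT_{y_i}N$ the norm $\norm{v}:=\sum_ie^{\kappa(n-i)}\abs{v_i}$. For $\xi$ in this space with $\xi_0=0$, define
\[
(\mathcal G\xi)_i:=\sum_{j\leq i}\partial F^{i-j}_{z_j}\Pi^-_{z_j}\xi_j-\sum_{j>i}\partial F^{i-j}_{z_j}\Pi^+_{z_j}\xi_j.
\]
Then $v=\mathcal G\xi$ satisfies $v_{i+1}=B_iv_i+\xi_{i+1}$ and $\Pi^+_{z_n}v_n=0$. Summing first over $i$ gives $\norm{\mathcal G\xi}\leq K\norm{\xi}$.

(a) Put $\xi(v)_{i+1}:=g_i(v_i)-B_iv_i$. The map $v\mapsto\mathcal G\xi(v)$ is $\frac12$-Lipschitz on the ball $\{\norm v\leq r\}$ and moves $0$ by at most $r/2$. Its fixed point is the required sequence.

(b) Take a unit vector $w_n$ in the image of $\Pi^+_{z_n}$, and put $w_i:=\partial F^{i-n}_{z_n}w_n$. Then $\norm w\leq K$. With $\xi(v)_{i+1}:=(B_i'-B_i)v_i$, the equation $v=w+\mathcal G\xi(v)$ has a solution with $\norm v\leq2K$. It satisfies $v_{i+1}=B_i'v_i$ and $\abs{v_0}\leq2Ke^{-\kappa n}$. Since $\Pi^+_{z_n}v_n=w_n$, it also satisfies $\abs{v_n}\geq1/K$.
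\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Suppose the conclusion fails. After replacing $f$ by $f^{-1}$ if necessary, there is an ergodic measure $\mu$ with top exponent $\lambda>0$. Choose, in this order, $\kappa_2\in(0,\lambda)$, an integer $Q$ and $\kappa_1>0$, such that neither $\kappa_1$ nor $\kappa_2$ is an exponent of $\mu$ and
\begin{equation}\label{eq:choice}
\kappa_2Q>2\log\Gamma(1)+\alpha\tau,\qquad\kappa_1Q\leq\alpha\tau/4.
\end{equation}
For $m\geq1$ put
\[
n:=Qm,\qquad r:=e^{-\alpha\tau m/2},\qquad\Delta:=\omega(\sqrt r).
\]
Below, constants do not depend on $m$.

By \eqref{eq:incr}, Lemma~\ref{lem:temp} applies to $g=\log\max(K_{\kappa_1},K_{\kappa_2})$, and gives $\sum_mb_{Qm}/m^2<\infty$. Comparing with \eqref{eq:admsum}, we find arbitrarily large $m$ with $b_{Qm}<\frac12\log(1/\Delta)$. For such $m$ there is a regular point $z=(x,y)$ with
\[
K_{\kappa_1}(z_i),\ K_{\kappa_2}(z_i)\leq K:=\Delta^{-1/2},\quad0\leq i\leq n.
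\]

Let $p$ and $k\leq2m+\ell$ be given by Lemma~\ref{lem:close} for $x,n,m$. Then $d(x_i,f^ip)^\alpha\leq Cr^2$ for $0\leq i\leq n$. For large $m$, the maps
\[
g_i:=\exp_{y_{i+1}}^{-1}\circ A(f^ip)\circ\exp_{y_i}
\]
are defined on the balls of radius $r$. By \eqref{eq:hyp} and \eqref{eq:interp},
\[
\abs{g_i(0)}\leq Cr^2,\qquad\norm{Dg_i-B_i}_0\leq C\omega(r)\leq C\Delta.
\]
By \eqref{eq:choice} we have $e^{\kappa_1n}\leq r^{-1/2}$, and hence
\[
\sum_{i<n}e^{\kappa_1(n-i-1)}\abs{g_i(0)}\leq Cr^{3/2}\leq Cr\Delta.
\]
Since $K\Delta=\Delta^{1/2}\to0$, Lemma~\ref{lem:perron}(a) applies with $\kappa=\kappa_1$ when $m$ is large. It gives an orbit $v_0,\dots,v_n$ of the maps $g_i$. Now apply Lemma~\ref{lem:perron}(b) with $\kappa=\kappa_2$ and $B_i'=Dg_i(v_i)$. The product of these maps is the derivative of $\exp_{y_n}^{-1}\circ A^n(p)\circ\exp_{y_0}$ at $v_0$. Thus
\[
\norm{DA^n(p)}_0\geq c\,\Delta\,e^{\kappa_2n}\geq c\,e^{(\kappa_2Q-\alpha\tau/4)m}.
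\]
On the other hand, $A^n(p)=A^{-k}(p)$ by \eqref{eq:wrap}, so $\norm{DA^n(p)}_0\leq\Gamma(1)^{2m+\ell}$. For large $m$ this contradicts \eqref{eq:choice}.
\end{proof}

\section{The transfer map and proof of Theorem~\ref{thm:pos}}\label{sec:transfer}

It remains to prove Proposition~\ref{prop:transfer}. We use Liv\v{s}ic's construction along a dense orbit. In this section $x,n,m,k,p$ are related as in Lemma~\ref{lem:close}.

\begin{proof}[Proof of Proposition~\ref{prop:transfer}, assertion (i)]
Fix $0<\eta<\alpha\tau/2$. The map $A^j(x)$ has Lipschitz constant at most $C_\eta e^{\eta\abs j}$. By \eqref{eq:wrap},
\[
A^{n-i-1}(f^{i+1}p)=A^{-(i+1+k)}(f^{i+1}p),
\]
so this map has Lipschitz constant at most $C_\eta e^{\eta(k+\min(i,n-i))}$. Replace the factors of $A^n(x)$ by those of $A^n(p)=A^{-k}(p)$ one at a time. This gives
\begin{equation}\label{eq:C0}
\norm{A^n(x)-A^{-k}(p)}_0\leq C_\eta\sum_{i<n}e^{\eta(k+\min(i,n-i))}d(f^ix,f^ip)^\alpha\leq C_\eta e^{\eta k-\alpha\tau m}.
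\end{equation}
Since $k\leq2m+\ell$, it follows that for every $m\geq0$,
\[
\abs{A^n(x)y-A^n(x)y'}\leq C_\eta e^{2\eta m}\big(\abs{y-y'}+e^{-\alpha\tau m}\big).
\]
Choose $m$ with $e^{-\alpha\tau m}$ comparable to $\abs{y-y'}$. We see that the maps $A^n(x)$ are uniformly H\"older with exponent $1-2\eta/(\alpha\tau)$. The same holds for negative $n$.

Next use \eqref{eq:C0} with $k=0$ and the largest $m$ allowed by Lemma~\ref{lem:close}. With $\gamma_1:=\alpha\tau/\log\Theta$ we get
\begin{equation}\label{eq:return}
\norm{A^n(x)-\id}_0\leq Cd(x,f^nx)^{\gamma_1}.
\end{equation}
(This is trivial if $d(x,f^nx)>c_1$, and it is POC if $x=f^nx$.)

Let $x_*$ have a dense forward orbit, and set $u(f^jx_*):=A^j(x_*)$ for $j\geq0$. If $x$ and $x'=f^nx$ lie on this orbit, then $u(x')=A^n(x)\circ u(x)$. So \eqref{eq:return} gives
\[
\norm{u(x)-u(x')}_0\leq Cd(x,x')^{\gamma_1},
\]
and $u$ extends to a H\"older map from $M$ to $C^0(N,N)$. Each $u(x)$ is a uniform limit of homeomorphisms which are uniformly H\"older together with their inverses. Hence it is a homeomorphism with the same bounds. Equation \eqref{eq:coh} follows by continuity.
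\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}, assertion (ii)]
For $y\in N$ put $B_y(x):=DA(x)(u(x)y)$. By \eqref{eq:coh},
\[
B_y^n(x):=B_y(f^{n-1}x)\cdots B_y(x)=DA^n(x)(u(x)y).
\]
Let $\gamma_2:=\min(\gamma_1,\alpha/2)$ and $c_2:=\gamma_2\tau$. By \eqref{eq:hyp}, \eqref{eq:interp} and assertion (i),
\[
\norm{B_y(x)-B_y(x')}\leq C\omega\big(d(x,x')^{\gamma_2}\big),
\]
uniformly in $y$. Consequently
\[
\sum_{i<n}\norm{B_y(f^ix)-B_y(f^ip)}\leq C\sum_{j\geq m}\omega(e^{-c_2j})\leq C\tilde\omega(e^{-c_2m})=:\Omega_m.
\]
Replacing the factors one at a time, and using $A^n(p)=A^{-k}(p)$, we get
\begin{equation}\label{eq:C1}
\norm{B^n_y(x)-DA^{-k}(p)(u(p)y)}\leq\Omega_m\max_{i+j=n-1}\Gamma(i)\Gamma(j).
\end{equation}
The maps $u(x)$ are onto, and the same estimate holds for $f^{-1}$. As the right side of \eqref{eq:rec} is nondecreasing in $n$, we conclude that \eqref{eq:rec} holds. Since $\tilde\omega$ is admissible, Lemma~\ref{lem:bounded} shows that $\Gamma$ is bounded. Hence the maps $u(x)^{\pm1}$ are uniformly Lipschitz, and the right side of \eqref{eq:C1} is at most $C\Omega_m$.

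Let $x$ and $x'=f^nx$ be nearby points on the forward orbit of $x_*$, so that
\[
Du(x')(y)=B^n_y(x)\,Du(x)(y).
\]
Use \eqref{eq:C1} with $k=0$ and the largest allowed $m$. It says that $B^n_y(x)$ is within $C\Omega_m$ of the orthogonal projection onto $T_{u(p)y}N$. That projection is within $Cd(x,p)^{\gamma_1}\leq C\Omega_m$ of the projection onto $T_{u(x)y}N$. Therefore
\[
\norm{Du(x')-Du(x)}_0\leq C\Omega_m\leq C\tilde\omega\big(d(x,x')^\gamma\big),\qquad\gamma:=c_2/\log\Theta.
\]
By density, every $u(x)$ is $C^1$ and this estimate holds on all of $M$. Having a Lipschitz inverse, $u(x)$ is a diffeomorphism.

Finally, use \eqref{eq:C1} with $x=x_*$ and arbitrary $m$, noting that $B^n_y(x_*)=Du(f^nx_*)(y)$. The derivative $DA^{-k}(p)$ is a product of $k\leq2m+\ell$ factors whose partial products are uniformly bounded. So it has modulus of continuity $C(m+1)\omega$. For $\abs{y-y'}\leq r$ we obtain
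\[
\norm{Du(x)(y)-Du(x)(y')}\leq C\big((m+1)\omega(r)+\tilde\omega(e^{-c_2m})\big),
\]
first on the orbit of $x_*$ and then for all $x$. Take $m=\lceil c_2^{-1}\log(1/r)\rceil$.
\end{proof}

\section{Nested words and proof of the remaining results}

From now on $M$ is infinite.

\subsection{Coding by return times}

We use an alphabet of three letters: the brackets $[$ and $]$, and the star $*$.

\begin{lemma}\label{lem:code}
To each letter $c$ one can assign an integer $m_c\geq1$ and a Lipschitz function $g_c\colon M\to\R$ with the following properties.
\begin{enumerate}[(a)]
\item The sets $O_c:=\{g_c>0\}$ are pairwise disjoint. If $x\in O_c$ and $0<t<m_c$, then $f^tx$ lies in none of them.
\item Given letters $(c_i)_{i\in\Z}$, put $t_0=0$ and $t_{i+1}=t_i+m_{c_i}$. Then some $x\in M$ satisfies $g_{c_i}(f^{t_i}x)\geq1$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be a periodic point, of period $n_0$. Take a loop of a fine pseudo-orbit from $p$ to $p$ through a fixed point of $M$ outside the orbit of $p$. Repeat it $n_0$ times, and follow the orbit of $p$ before and after. By (H2) and (H3) we get a nonperiodic point $z$ with $f^{n_0n}z\to p$ as $n\to\pm\infty$. Thus there is $\varepsilon>0$ such that $d(f^tz,z)\geq4\varepsilon$ for all $t\neq0$.

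Let the $m_c$ be three distinct large multiples of $2n_0$. Put $\varphi(x):=2-d(x,z)/\varepsilon$ and
\[
g_c:=\min\Big\{\varphi,\ \varphi\circ f^{m_c},\ \min_{0<t<m_c}(-\varphi\circ f^t)\Big\}.
\]
Points of $O_c$ lie in $\{\varphi>0\}$ and first return to that set at time $m_c$. This proves (a).

For (b), consider the sequence equal to $f^{t-t_i}z$ at time $t$, where $i$ minimizes $\abs{t-t_i}$. Its jumps are arbitrarily small when the $m_c$ are large, because the points $f^{\pm m_c/2}z$ are close to $p$. So it is $\varepsilon$-shadowed by the orbit of some $x$. Then $\varphi(f^tx)\geq1$ at the times $t_i$, and $\varphi(f^tx)\leq-1$ at all other times.
\end{proof}

\subsection{Cocycles from nested words}

Fix finitely many flows $\phi_k^s$ on $N$, generated by $C^{1,\omega}$ vector fields $X_k$. For bounded $s$, the maps $\phi_k^s$ are bounded in $C^{1,\omega}$ by Gronwall's inequality. Since $\partial_s\phi_k^s=X_k\circ\phi_k^s$, the curve $s\mapsto\phi_k^s$ is locally Lipschitz in $\Diff^{1,\omega}(N)$.

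Let $W_0,W_1,\dots$ be words of strictly increasing lengths $\abs{W_j}$. Suppose each $W_j$ consists of one pair of brackets enclosing a concatenation of stars and words $W_i$ with $i<j$. A \emph{block} of $W_j$ is a subword running from an opening bracket to the matching closing bracket. Every block is a copy of some $W_i$, and $W_j$ itself counts as a block.

Suppose further that each $W_j$ issues finitely many \emph{instructions}. An instruction attaches a map $\phi_k^s$ to one letter of $W_j$, which may lie inside a smaller block. Let $\sigma_j$ be the sum of the numbers $\abs s$ over the instructions issued by $W_j$. To \emph{read} a subword of $W_j$ is to apply, from left to right, the maps attached to its letters by all the blocks of $W_j$. We call these data a \emph{scheme} if, for every $j$:
\begin{enumerate}[(S1)]
\item no letter of $W_j$ receives more than one instruction from the blocks of $W_j$;
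\item for every $\chi\in[0,1]$, reading $W_j$ gives the identity when the times $s$ in the instructions issued by $W_j$ itself are multiplied by $\chi$ and those of its proper blocks are unchanged.
\end{enumerate}

\begin{proposition}\label{prop:scheme}
There is $R>1$, depending only on $f$, with the following property. For every scheme with $\sum_j\sigma_jR^{\abs{W_j}}<\infty$ there is a Lipschitz cocycle $A\colon M\to\Diff^{1,\omega}(N)$ which satisfies POC and takes its values among the maps $\phi_k^s$. Every map obtained by reading a subword of some $W_j$ equals $A^n(x)$ for some $x$ and $n$.
\end{proposition}

\begin{proof}
For $W_j=c_0\cdots c_{n-1}$ put $t_i:=m_{c_0}+\dots+m_{c_{i-1}}$ and
\[
\mu_j(x):=\min_{0\leq i<n}g_{c_i}(f^{t_i}x),\qquad
\chi_j:=\min\big\{1,\ 2^{j+1}(\mu_j-1+2^{-j})^+\big\}.
\]
If $\chi_j(f^tx)>0$, we say that $W_j$ \emph{occurs} on the orbit of $x$ at time $t$, with \emph{strength} $\chi_j(f^tx)$. In that case $\mu_j(f^tx)>1-2^{-j}$, so all the proper blocks of this occurrence occur with strength $1$.

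Label each visit of an orbit to $O_c$ with the letter $c$. By Lemma~\ref{lem:code}(a), an occurrence of $W_j$ occupies consecutive visits, and their labels spell $W_j$. Matching of brackets then shows that two occurrences on one orbit are either disjoint, or one is a block of the other.

For each $k$ define
\[
s_k(x):=\sum_j\sum s\,\chi_j(f^{-t_i}x),
\]
where the inner sum runs over the instructions of $W_j$ that attach a map $\phi_k^s$ to a letter $c_i$. Let $R:=2\Theta^{\max_cm_c}$. Since $\abs{W_j}\geq j$, the function $\chi_j\circ f^{-t_i}$ has Lipschitz constant at most $CR^{\abs{W_j}}$. So each $s_k$ is Lipschitz. By (S1) and the nesting of occurrences, at any point $x$ at most one term in all these sums is nonzero. Define $A(x):=\phi_k^{s_k(x)}$ if $s_k(x)\neq0$, and $A(x):=\id$ if all $s_k(x)$ vanish.

The distance from $A(x)$ to $A(x')$ is at most $C\sum_k\abs{s_k(x)-s_k(x')}$. This is clear if both maps belong to the same flow, and otherwise we compare each with the identity. Thus $A$ is Lipschitz.

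Let $p\in\Fix(f^n)$. An occurrence on the orbit of $p$ is disjoint from its translate by $n$, since the two have the same length. So occurrences have bounded length, and each lies in a maximal one. By (S2), the product of $A$ along a maximal occurrence is the identity. Outside the maximal occurrences, $A=\id$. Hence the product over one period is the identity if we start at the beginning of a maximal occurrence (or anywhere, if there are none). This product is conjugate to $A^n(p)$, so POC holds.

Finally, apply Lemma~\ref{lem:code}(b) to the sequence consisting of $W_j$ with infinitely many stars on both sides. On the resulting orbit, $W_j$ occurs with strength $1$ and is maximal. This gives the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:neg}}

We construct products $U_j$ of the cocycle, of length $O(2^j)$, which act on a thin parallelogram as shears of slope $\nu_j$. Conjugating a tiny shear of slope $\delta_j$ by $U_j$ will produce $U_{j+1}$, with $\nu_{j+1}=\delta_j\nu_j^2$. The failure of \eqref{eq:adm} is what keeps $\log\nu_j$ proportional to $2^j$.

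\subsubsection*{Step 1: the parameters}
For a large number $\Lambda$ and $j\geq1$, put
\[
\delta_j:=\omega(e^{-2^j\Lambda}),\qquad\nu_1:=e^{2\Lambda},\qquad\nu_{j+1}:=\delta_j\nu_j^2,\qquad\rho_j:=\frac{2}{\delta_j\nu_j}.
\]
We may assume $\delta_j\leq1$. By monotonicity of $\omega$,
\[
\frac1\Lambda\sum_{j\geq1}2^{-j}\log\frac1{\delta_j}\leq2\int_{2\Lambda}^\infty\frac1{t^2}\log\frac1{\omega(e^{-t})}\,dt.
\]
As $\omega$ is not admissible, the right side is at most $1/10$ for large $\Lambda$. Then $\delta_j\geq e^{-0.1\cdot2^j\Lambda}$ and
\[
2^{-j}\log\nu_j=\Lambda-\sum_{i<j}2^{-i-1}\log\frac1{\delta_i}\in[0.9\Lambda,\Lambda].
\]
Consequently
\begin{equation}\label{eq:rho}
e^{-2^j\Lambda}\leq1/\nu_j\leq\rho_j\leq2e^{-0.8\cdot2^j\Lambda}.
\end{equation}
In particular $\delta_j\leq\omega(\rho_j)$. Increasing $\Lambda$, we also have $\rho_1\leq1/100$, $\rho_{j+1}\leq\rho_j/100$ and $0.8\Lambda>20\log R$.

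\subsubsection*{Step 2: four flows}
Let $\vartheta$ be a smooth function supported in $[-2,2]$, with $\vartheta(a)=a$ on $[-1,1]$. Define
\[
\psi(a):=-\sum_{j\geq1}\delta_j\rho_j\,\vartheta(a/\rho_j-3).
\]
The $j$-th term is supported in $[\rho_j,5\rho_j]$, and these intervals are disjoint. Between two points at distance $r$, the derivative of the $j$-th term varies by at most
\[
C\omega(\rho_j)\min(1,r/\rho_j)\leq C\omega(r).
\]
Hence $\psi$ is of class $C^{1,\omega}$. Moreover,
\begin{equation}\label{eq:psi}
\psi(a+3\rho_j)=-\delta_ja,\qquad\psi(a-3\rho_j)=0,\qquad\text{for }\abs a\leq\rho_j.
\end{equation}

Take a chart $(a,b,w)\in\R\times\R\times\R^{q-2}$ of $N$ that contains $[-3,3]^q$ and in which the given volume is a constant multiple of Lebesgue measure. Let $\zeta$ be a smooth function, compactly supported in the chart and equal to $1$ near the square $[-2,2]^2\times\{0\}$. Consider the vector fields
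\[
\partial_b(\zeta H)\,\partial_a-\partial_a(\zeta H)\,\partial_b,\qquad H=b,\quad \tfrac12b^2,\quad-\tfrac12a^2,\quad-\int_0^a\psi.
\]
They are $C^{1,\omega}$ and divergence-free. Omitting the coordinate $w=0$, their flows are
\begin{align*}
T^s(a,b)&=(a+s,b),& S^s(a,b)&=(a+sb,b),\\
V^s(a,b)&=(a,b+sa),& h^s(a,b)&=(a,b+s\psi(a)).
\end{align*}
Each formula holds whenever the initial point and the stated final point both lie in the square.

Write $h=h^1$ and $E(s):=T^sh^{-1}T^{-2s}hT^s$. Then $E(-s)=E(s)^{-1}$ on all of $N$. By \eqref{eq:psi}, the map $E_j:=E(3\rho_j)$ satisfies
\begin{equation}\label{eq:Ej}
E_j(a,b)=(a,b-\delta_ja),\qquad\text{for }\abs a\leq\rho_j,\ \abs b\leq1.
\end{equation}
Thus all the shears we need are obtained from the single nonsmooth map $h$ and very small translations.

\subsubsection*{Step 3: the recursion}
Define
\[
U_1:=S^{\nu_1},\qquad U_{j+1}:=V^{-1/\nu_j}\,U_j\,E_j\,U_j^{-1}\,V^{1/\nu_j}.
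\]
We claim that
\begin{equation}\label{eq:shear}
U_j(a,b)=(a+\nu_jb,b)\qquad\text{whenever }\abs a\leq1\text{ and }\abs{a+\nu_jb}\leq1.
\end{equation}
This is clear for $j=1$. Assume it for $j$. Let $a':=a+\nu_{j+1}b$, and suppose $\abs a,\abs{a'}\leq1$. Then $\abs b\leq2/\nu_{j+1}$, so $\abs{\nu_jb}\leq\rho_j$. The five factors of $U_{j+1}$ act as follows:
\begin{align*}
(a,b)&\mapsto(a,\ b+a/\nu_j)\mapsto(-\nu_jb,\ b+a/\nu_j)\\
&\mapsto(-\nu_jb,\ b+a'/\nu_j)\mapsto(a',\ b+a'/\nu_j)\mapsto(a',b).
\end{align*}
The second and fourth arrows are instances of \eqref{eq:shear}, because $a$, $a'$ and $-\nu_jb$ lie in $[-1,1]$. The third is \eqref{eq:Ej}, because $a/\nu_j+\delta_j\nu_jb=a'/\nu_j$. This proves the claim.

In particular, $U_j(0,0)=(0,0)$ and $U_j(0,1/\nu_j)=(1,1/\nu_j)$. So the family $\{U_j\}$ is not equicontinuous.

\subsubsection*{Step 4: the scheme}
Consider the words
\[
W_0:=[\,{*}\,{*}\,{*}\,],\qquad W_1:=[\,{*}\,W_0\,{*}\,],\qquad W_{j+1}:=[\,{*}\,W_j\,{*}\,W_0\,{*}\,W_j\,{*}\,].
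\]
For $j\geq1$ we have $\abs{W_j}=10\cdot2^j-11$. We call the copy of $W_0$ in the middle of $W_j$ its \emph{center}. The instructions are as follows.
\begin{itemize}
\item $W_0$ attaches $h$ and $h^{-1}$ to its second and fourth letters. We call its first, third and fifth letters \emph{free}.
\item $W_1$ attaches $S^{-\nu_1}$ and $S^{\nu_1}$ to its two displayed stars, in this order.
\item $W_{j+1}$ attaches $V^{1/\nu_j},V^{-1/\nu_j},V^{1/\nu_j},V^{-1/\nu_j}$ to its four displayed stars. It also attaches $T^s,T^{-2s},T^s$ to the free letters of the center of each displayed copy of $W_j$, with $s=-3\rho_j$ for the first copy and $s=3\rho_j$ for the second.
\end{itemize}
Condition (S1) holds, since the free letters of the center of a block are addressed only by the next larger block. Reading a center that carries $T^s,T^{-2s},T^s$ gives $E(s)$.

By induction, reading the part of $W_j$ before its center gives $U_j^{-1}$, and reading the part after it gives $U_j$. Indeed, if the times issued by $W_{j+1}$ are multiplied by $\chi$, its two parts give
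\[
V^{-\chi/\nu_j}\,U_j\,E(\mp3\chi\rho_j)\,U_j^{-1}\,V^{\chi/\nu_j}.
\]
These maps are inverse to each other, and they equal $U_{j+1}^{\mp1}$ for $\chi=1$. The center of $W_{j+1}$ gives $h^{-1}h=\id$. So (S2) holds for $W_{j+1}$, and it is obvious for $W_0$ and $W_1$.

Finally, $\sigma_{j+1}=4/\nu_j+24\rho_j$ and $\abs{W_{j+1}}\leq20\cdot2^j$. By \eqref{eq:rho} and the choice of $\Lambda$, the series $\sum\sigma_jR^{\abs{W_j}}$ converges. Proposition~\ref{prop:scheme} gives a volume-preserving Lipschitz cocycle $A$ which satisfies POC and has every $U_j$ among its products $A^n(x)$.

Suppose \eqref{eq:coh} had a continuous solution $u\colon M\to\Homeo(N)$. Then all the maps $A^n(x)=u(f^nx)\circ u(x)^{-1}$ would lie in a compact subset of $\Homeo(N)$, and so would be equicontinuous. This contradicts Step 3. \qed

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
The first statement combines Theorems~\ref{thm:pos}(i) and~\ref{thm:neg}. For the second, choose $\gamma\in(1/p,1)$. For small $r$,
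\[
\tilde\omega(r)\leq\omega(r)^{1-\gamma}\int_0^r\omega(s)^\gamma\,\frac{ds}s\leq C\omega(r)^{1-\gamma}.
\]
So $\tilde\omega$ is admissible whenever $\omega$ is, and Theorem~\ref{thm:pos}(ii) applies. The converse is again Theorem~\ref{thm:neg}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:loss}}

In case (ii), let $\omega(r)=r^\beta$. Take a chart $(a,w)\in\R\times\R^{q-1}$ and a smooth cutoff function $\zeta$ equal to $1$ near the origin. Let $T^s$ and $h^s$ be the flows of
\[
\zeta\,\partial_a\qquad\text{and}\qquad\zeta\cdot\Big(\int_0^a\omega(\abs t)\,dt\Big)\partial_a.
\]
Both preserve the axis $w=0$, on which we now compute. Near $0$, the map $h:=h^1$ satisfies
\[
h(0)=0,\qquad\varphi(a):=\log h'(a)=\int_0^1\omega(\abs{h^s(a)})\,ds.
\]
So $\varphi(0)=0$, and $\varphi(a)\geq\omega(a)$ for small $a>0$.

Fix a small $\varepsilon<R^{-12}$, and put $a_j:=\varepsilon^j$ and
\[
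E_j:=h^{-1}\,T^{-h(a_j)}\,h\,T^{a_j}.
\]
Let $W_0$ and its instructions be as in Step 4, with the present $h$. Let $W_j:=[\,W_0\,W_{j-1}\,W_0\,]$ for $j\geq1$. The word $W_j$ attaches $T^{a_j},T^{-h(a_j)}$ to the first and third letters of its first displayed $W_0$. It attaches $T^{h(a_j)},T^{-a_j}$ to the third and fifth letters of its last one.

Reading these two blocks gives $E_j$ and $E_j^{-1}$, and the two results remain mutually inverse when the times are multiplied by $\chi$. So we have a scheme, with $\abs{W_j}=12j+5$ and $\sigma_j\leq C\varepsilon^j$. Proposition~\ref{prop:scheme} gives a Lipschitz cocycle satisfying POC whose products include the maps $G_j:=E_1\circ\cdots\circ E_j$.

We have $E_j(0)=0$ and, for $a$ near $0$,
\begin{equation}\label{eq:der}
\log E_j'(a)=\varphi(a+a_j)-\varphi(E_j(a)).
\end{equation}
Therefore $\log G_j'(0)\geq\sum_{i\leq j}\omega(\varepsilon^i)$. If $\tilde\omega$ is infinite, this tends to infinity. The products of a coboundary in $\Diff^1(N)$ are bounded in $C^1$, so (i) follows.

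In case (ii), $\varphi$ is smooth near each $a_i$, and $\varphi(a)=(1+o(1))\abs a^\beta$ as $a\to0$. Also $E_i'(0)\geq1$. By \eqref{eq:der} and the chain rule,
\[
\liminf_{a\downarrow0}\frac{\log G_j'(0)-\log G_j'(a)}{a^\beta}\geq j.
\]
As $G_j'(0)\geq1$, the $\beta$-H\"older constant of $G_j'$ is at least $j$. The products of a coboundary in $\Diff^{1+\beta}(N)$ are bounded in $C^{1+\beta}$, so (ii) follows. \qed

\begin{thebibliography}{AKL18}

\bibitem[AKL18]{AKL} A.~Avila, A.~Kocsard and X.-C.~Liu, \emph{Liv\v{s}ic theorem for diffeomorphism cocycles}, Geom. Funct. Anal. \textbf{28} (2018), 943--964; arXiv:1711.02135.

\bibitem[Boc02]{Boc02} J.~Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam. Systems \textbf{22} (2002), 1667--1696.

\bibitem[Boc25]{Boc25} J.~Bochi, \emph{An isolated Lyapunov exponent}, arXiv:2503.23054.

\bibitem[BCS13]{BCS} C.~Bonatti, S.~Crovisier and K.~Shinohara, \emph{The $C^{1+\alpha}$ hypothesis in Pesin theory revisited}, arXiv:1306.6391.

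\bibitem[GG17]{GG} G.~Grabarnik and M.~Guysinsky, \emph{Liv\v{s}ic theorem for Banach rings}, Discrete Contin. Dyn. Syst. \textbf{37} (2017), 4379--4390.

\bibitem[Hur17]{Hur} S.~Hurtado, \emph{Examples of diffeomorphism group cocycles with no periodic approximation}, arXiv:1705.06361.

\bibitem[JZ26]{JZ} O.~Jenkinson and H.~Zhao, \emph{Sharpness of the Dini condition in Liv\v{s}ic's theorem and the Ma\~n\'e lemma}, arXiv:2611.38520.

\bibitem[Kal11]{Kal} B.~Kalinin, \emph{Liv\v{s}ic theorem for matrix cocycles}, Ann. of Math. \textbf{173} (2011), 1025--1042.

\bibitem[KH95]{KH} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem[KP16]{KP} A.~Kocsard and R.~Potrie, \emph{Liv\v{s}ic theorem for low-dimensional diffeomorphism cocycles}, Comment. Math. Helv. \textbf{91} (2016), 39--64; arXiv:1409.4138.

\bibitem[Liv71]{Liv71} A.~N.~Liv\v{s}ic, \emph{Certain properties of the homology of Y-systems}, Mat. Zametki \textbf{10} (1971), 555--564.

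\bibitem[Liv72]{Liv72} A.~N.~Liv\v{s}ic, \emph{Cohomology of dynamical systems}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{36} (1972), 1296--1320.

\bibitem[LW10]{LW} R.~de~la~Llave and A.~Windsor, \emph{Liv\v{s}ic theorems for non-commutative groups including diffeomorphism groups and results on the existence of conformal structures for Anosov systems}, Ergodic Theory Dynam. Systems \textbf{30} (2010), 1055--1100.

\bibitem[NT95]{NT} V.~Ni\c{t}ic\u{a} and A.~T\"or\"ok, \emph{Cohomology of dynamical systems and rigidity of partially hyperbolic actions of higher-rank lattices}, Duke Math. J. \textbf{79} (1995), 751--810.

\bibitem[Pug84]{Pugh} C.~Pugh, \emph{The $C^{1+\alpha}$ hypothesis in Pesin theory}, Publ. Math. IH\'ES \textbf{59} (1984), 143--161.

\bibitem[Rue78]{Rue} D.~Ruelle, \emph{Thermodynamic formalism}, Addison-Wesley, 1978.

\bibitem[Sad18]{Sad18} V.~Sadovskaya, \emph{Boundedness and invariant metrics for diffeomorphism cocycles over hyperbolic systems}, arXiv:1808.10091.

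\bibitem[Sad26]{Sad26} V.~Sadovskaya, \emph{Periodic data conjugacy for diffeomorphism cocycles}, arXiv:2610.35460.

\bibitem[Sch98]{Sch} S.~J.~Schreiber, \emph{On growth rates of subadditive functions for semiflows}, J. Differential Equations \textbf{148} (1998), 334--350.

\end{thebibliography}

\end{document}
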